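# Completely rational chiral nets are diffeomorphism covariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weiner's conjecture that a Möbius covariant net on the circle is diffeomorphism covariant as soon as its symmetry extends to the $C^1$ piecewise Möbius maps. It follows that every completely rational net has a stress-energy tensor. For regular nets, and in particular for strongly additive nets, we obtain a purely operator-algebraic characterization of diffeomorphism covariance. No pointlike fields, energy bounds or nuclearity conditions are assumed.

## 1. Introduction

A chiral quantum field theory can be described by a Möbius covariant net of von Neumann algebras on the circle. Much of the structure theory needs covariance under all diffeomorphisms, that is, a stress-energy tensor. This is imposed as a separate axiom. It fails for the derivatives of the $U(1)$ current [Kö] and for infinite tensor products [CW]. The main question left open in Weiner's thesis [W] is which property of the local algebras forces it.

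### Definitions

Hilbert spaces are separable. An *interval* is a nonempty, nondense open arc $I$, and $I'$ is the interior of its complement. A *net* $(\mathcal A,U,\Omega)$ on $\mathcal H$ is a local Möbius covariant net with positive energy and a unique, cyclic vacuum, as in [W, §2.1].

A projective unitary representation $U$ of a group of homeomorphisms of the circle is *local* if $U(g)\in\mathcal A(I)$ whenever $g$ is the identity on $I'$. Let $G$ be the group of orientation-preserving $C^1$ diffeomorphisms that are piecewise Möbius, with finitely many pieces. A net is:

- *conformal* if $U$ extends to a strongly continuous local projective representation of $\mathrm{Diff}^+(S^1)$ with $U(g)\mathcal A(I)U(g)^*=\mathcal A(gI)$;
- *piecewise Möbius covariant* if $U$ extends to a local projective representation of the abstract group $G$;
- *regular* if the algebras of the intervals obtained by removing finitely many points (at least two) from the circle always generate $B(\mathcal H)$;
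- *strongly additive* if $\mathcal A(I_1)\vee\mathcal A(I_2)=\mathcal A(I)$ whenever $I_1,I_2$ are obtained by removing a point from $I$;
- *completely rational* [KLM] if it is split and strongly additive and its two-interval inclusions have finite index.

Weiner's definition of piecewise Möbius covariance also requires continuity and covariance, so it implies ours.

### Previously known results

The split property gives local implementations of symmetries [BDL], but that result does not produce a density. Weiner introduced the following condition, where $I_1,I_2$ are obtained by removing a point from $I$.

> $(*)$ There is a continuous one-parameter automorphism group of $\mathcal A(I)$ that restricts to a modular group on $\mathcal A(I_1)$ and to a time-reversed modular group on $\mathcal A(I_2)$.

He proved the following. All operator-valued weights are normal, semifinite and faithful.

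- **(W1)** Conformal nets satisfy $(*)$. Regular nets satisfying $(*)$ are piecewise Möbius covariant [W, Lemma 4.3.1, Theorem 4.2.6].
- **(W2)** For strongly additive nets, $(*)$ is equivalent to the existence of an operator-valued weight $\mathcal A(I)\to\mathcal A(I_1)$ [W, Theorem 4.2.6].
- **(W3)** A split regular net whose two-interval inclusions admit operator-valued weights is piecewise Möbius covariant [W, Theorem 4.3.3].
- **(W4)** The dual net of a conformal net is piecewise Möbius covariant [W, Corollary 4.3.2].

He conjectured that piecewise Möbius covariance implies diffeomorphism covariance, and in particular that completely rational nets are conformal [W, Chapter 4 and §6.1]. To my knowledge both statements have remained open. Later general theorems start from diffeomorphism covariance. It implies the split property [MTW], covariance under piecewise smooth $C^1$ maps [DIT], the trace class condition [HT2], and the existence of an underlying unitary vertex operator algebra [HT1].

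### New results

**Theorem A.** *A net is conformal if and only if it is piecewise Möbius covariant.*

The new implication is "if". The other is essentially known (compare [DIT]), and we include a short proof.

**Theorem B.** *Every completely rational net is conformal. More generally, so is every split regular net whose two-interval inclusions admit operator-valued weights.*

**Theorem C.** *A regular net is conformal if and only if it satisfies $(*)$. A strongly additive net is conformal if and only if there is an operator-valued weight $\mathcal A(I)\to\mathcal A(I_1)$.*

Theorems B and C follow at once from Theorem A and (W1)–(W3).

**Corollary D.**

1. *Every completely rational net satisfies the trace class condition and is generated by a unitary vertex operator algebra.*
2. *The dual net of a conformal net is conformal and split.*
3. *Strongly additive conformal nets correspond exactly to the standard half-sided modular inclusions of factors that admit an operator-valued weight.*

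Part 1 follows from Theorem B and [HT1, HT2]. Part 2 follows from Theorem A, (W4) and [MTW]. It answers the question in [W, §2.5] about the duals of the Virasoro nets with $c>1$. Part 3 is Theorem C combined with the correspondence of [GLW] between strongly additive nets and standard half-sided modular inclusions.

The split property cannot be dropped from Theorem B. The infinite tensor power of a nontrivial completely rational net of two-interval index 1 is strongly additive and has index 1. By [CW] it is not conformal.

### Method

We study flows on the double cover of the circle that are glued from four dilations. The key step is a monotonicity inequality for their generators (Section 3), obtained from relative modular operators by a scaling limit. It yields positivity of energy on the double cover and linear energy bounds (Section 4). These bounds force the generators to depend linearly on the vector field, which produces a local field $T$ (Section 5). Section 6 proves the Virasoro relations for $T$, and Section 7 returns to the original circle.

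The double cover was used for two-interval problems in [SW, LX, W06]. Modular Hamiltonians are used to build Virasoro generators, under physical hypotheses, in [KLLMS]. Section 6 is in the spirit of the Lüscher–Mack theorem, but has to work without an invariant vector.

## 2. Piecewise Möbius flows

Write the circle as $S=\mathbb R\cup\{\infty\}\cong\mathbb R/\pi\mathbb Z$, with $x=\tan\theta$. Let $q:\tilde S=\mathbb R/2\pi\mathbb Z\to S$ be the double cover. The group $\mathrm{SL}_2(\mathbb R)$ acts on $\tilde S$, covering the Möbius group. We write vector fields as functions of $\theta$. Both groups have Lie algebra
$$\mathfrak m=\operatorname{span}_{\mathbb R}\{1,\cos2\theta,\sin2\theta\}.$$
Evaluation at three points distinct modulo $\pi$ is an isomorphism $\mathfrak m\to\mathbb R^3$. For $0<b-a<\pi$, the dilation field of $(a,b)$ is
$$d_{(a,b)}(\theta)=\frac{\sin(\theta-a)\sin(b-\theta)}{\sin(b-a)}\in\mathfrak m .$$
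Its slope is $1$ at $a$ and $-1$ at $b$.

We use the standard properties of nets [W, Chapter 2]: the Reeh–Schlieder property, Haag duality, factoriality, additivity, inner and outer continuity, and the Bisognano–Wichmann formula $\Delta_I^{it}=U(\exp(-2\pi t\,d_I))$. In particular, the algebras of any cover of $S$ by intervals generate $B(\mathcal H)$.

A *PM map* is an orientation-preserving $C^1$ diffeomorphism, between compact arcs or between the circles $S,\tilde S$, that is locally Möbius away from finitely many points. These points are its *knots*.

Between any two compact arcs there is a PM map with prescribed positive derivatives at the endpoints. By subdivision it suffices to see this for maps $g:[0,1]\to[0,1]$. A Möbius map $[a,b]\to[a',b']$ can have any endpoint derivatives with product $((b'-a')/(b-a))^2$. So two pieces $[0,\frac12]\to[0,y]$ and $[\frac12,1]\to[y,1]$ give an arbitrary $g'(0)$, with $g'(0)/g'(1)=(y/(1-y))^2$. We use this freely to extend PM maps and to cut them off.

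**Until the converse in Section 7, $\mathcal A$ is piecewise Möbius covariant.** A unitary *represents* $U(g)$ if it is a lift of this projective unitary.

By locality, the restriction of $\operatorname{Ad}U(g)$ to $\mathcal A(I)$ depends only on $g|_I$. Also
$$\operatorname{Ad}U(g)\,\mathcal A(I)=\mathcal A(gI).\tag{1}$$
Indeed, after composing with a Möbius map we may assume $gI=I$. For every $J\Supset I$, the map $g|_I$ extends to an element supported in $J$. Thus $\operatorname{Ad}U(g)\mathcal A(I)\subset\bigcap_J\mathcal A(J)=\mathcal A(I)$, and the same holds for $g^{-1}$.

Consequently every PM map $k:\bar I\to\bar J$ between intervals of $S$ induces an isomorphism $\alpha_k:\mathcal A(I)\to\mathcal A(J)$. These isomorphisms respect composition and restriction. If $g$ is supported in $\bar I$, then $\alpha_k(U(g))=U(kgk^{-1})$.

Fix a PM map $h:\tilde S\to S$. For intervals $I\subset\tilde S$ and PM maps $g:\tilde S\to\tilde S$, put
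$$\mathcal B(I)=\mathcal A(hI),\qquad V(g)=U(hgh^{-1}).$$

A *configuration* is a tuple $X=(x_1,x_2,x_3,x_4)\in\mathbb R^4$ with $0<x_{i+1}-x_i<\pi$ for $i=1,\dots,4$, where $x_5=x_1+2\pi$. Define a $C^1$ vector field on $\tilde S$ by
$$a_X=(-1)^{i+1}d_{(x_i,x_{i+1})}\quad\text{on }[x_i,x_{i+1}].$$
Its flow consists of PM maps with knots in $X$, since the one-sided derivatives agree at each $x_i$.

Call $X$ *symmetric* if $x_3=x_1+\pi$ and $x_4=x_2+\pi$. In that case $a_X=d_{(x_1,x_2)}\in\mathfrak m$. Call $X$ *generic* if $x_3\ne x_1+\pi$.

**Lemma 1.**

(a) *$V$ is strongly continuous on $\mathrm{SL}_2(\mathbb R)$ and on each flow $\exp(ta_X)$.*

(b) *Suppose $X_n\to X$, and $W_n$ represents $V(\exp(ta_{X_n}))$ for a fixed $t$. Then every weak limit point of $(W_n)$ is a scalar multiple of a representative of $V(\exp(ta_X))$.*

*Proof.* Let $g_\lambda\in G$ be either $hmh^{-1}$ or $h\exp(ta_X)h^{-1}$, with $\lambda=m$ or $\lambda=(t,X)$ near a given $\lambda_0$. We claim that, near each point of $S$, $g_\lambda$ agrees with a product of fixed elements of $G$ and Möbius maps depending continuously on $\lambda$.

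Locally $h^{\pm1}$ contribute fixed factors, so only the knots of $\exp(ta_X)$ need attention. Near a knot this map has the form $m_1(\lambda)k_{s(\lambda)}m_2(\lambda)$, with $m_1,m_2,s$ continuous. Here $k_s(x)=x$ for $x\le0$ and $k_s(x)=x/(1+sx)$ for $x\ge0$. Put $s_0=s(\lambda_0)$ and $r=s-s_0+1$. Near $0$ we have $k_s=k_rk_{s_0-1}$ and $k_r(x)=k_1(rx)/r$. This proves the claim.

By compactness and additivity there is a weakly dense $*$-algebra $\mathfrak A\subset B(\mathcal H)$ such that, on a fixed neighbourhood of $\lambda_0$, the map $\lambda\mapsto\operatorname{Ad}U(g_\lambda)(y)$ is $*$-strongly continuous for each $y\in\mathfrak A$. A limit point $W$ in (b) therefore satisfies $Wy=\operatorname{Ad}U(g_{\lambda_0})(y)W$ on $\mathfrak A$. This gives (b).

By Kaplansky's theorem and separability, each rank-one projection is a strong limit of a sequence in $\mathfrak A$. Hence all functions $\lambda\mapsto|\langle\xi,U(g_\lambda)\eta\rangle|^2$ are Borel. Such functions generate the Borel structure of the projective unitary group. Borel homomorphisms between Polish groups are continuous, which gives (a). ∎

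Thus $V(\exp(ta_X))$ is represented by $e^{itK_X}$ for a self-adjoint operator $K_X$, unique up to an additive constant.

## 3. Monotonicity

For self-adjoint $A,B$, write $A\preceq B$ if $e^{2\pi A}\le e^{2\pi B}$ as closed quadratic forms. This relation is transitive, and it is equivalent to $-B\preceq-A$. Let $A_+$ denote the positive part of $A$.

**Lemma 2.**

(a) *If $A\preceq B$ and $\psi\in\operatorname{dom}B$, then $\|A_+\psi\|^2\le\|B\psi\|^2+\|\psi\|^2$. If also $\psi\in\operatorname{dom}A$, then $\langle\psi,A\psi\rangle\le\langle\psi,B\psi\rangle$.*

(b) *If $A_n\preceq B_n$ and $e^{itB_n}e^{-itA_n}\to e^{itB}e^{-itA}$ weakly for each real $t$, then $A\preceq B$.*

*Proof.* (a) Let $\nu(x)=1-(1+e^{2\pi x})^{-1}$. Monotonicity of resolvents gives $\nu(A-R)\le\nu(B-R)$ for all real $R$. The function $\nu$ is the distribution function of a symmetric random variable $Z$ of variance $1/12$. Hence
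$$x_+^2\le\int_0^\infty2R\,\nu(x-R)\,dR=\mathbb E\,(x+Z)_+^2\le x^2+1 .$$
Integrating against spectral measures gives the first claim. The second follows in the same way from $x=\int_{\mathbb R}(\nu(x-R)-\nu(-R))\,dR$.

(b) Since $A_n\preceq B_n$, the function $e^{itB_n}e^{-itA_n}$ extends to a weakly continuous contraction-valued function on $0\le\operatorname{Im}t\le\pi$, holomorphic in the interior [SZ, §9.24].

Take unit vectors $\xi,\eta$ with compact spectral support for $B,A$ respectively, and let $F_n$ be the corresponding matrix elements. The function $F(t)=\langle e^{-i\bar tB}\xi,e^{-itA}\eta\rangle$ is entire and bounded on the strip, and $F_n\to F$ on $\mathbb R$. The Poisson inequality for $\log|F_n-F|$ and Fatou's lemma give $F_n\to F$ inside the strip. So $|F(i\pi)|\le1$. This says that $e^{-\pi B}e^{\pi A}$ is a contraction, that is, $A\preceq B$. ∎

The next lemma compares an arc with the circle obtained by gluing its two ends together. For $0<\varepsilon<\frac12$ define $j_\varepsilon:[0,1]\to[-\infty,\infty]$ by
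$$j_\varepsilon(x)=2\varepsilon-\varepsilon^2/x\ \text{ on }[0,\varepsilon],\qquad j_\varepsilon(x)=x\ \text{ on }[\varepsilon,1-\varepsilon],\qquad j_\varepsilon(1-x)=1-j_\varepsilon(x).$$
Put $j=j_{1/4}$. The map $j_\varepsilon j^{-1}$ is affine with the same slope near $+\infty$ and near $-\infty$, so it lies in $G$. Let $W_\varepsilon$ represent $U(j_\varepsilon j^{-1})$. Similarly, if $\phi\in G$ preserves $[0,1]$ and $\phi'(0)=\phi'(1)$, then $j\phi j^{-1}\in G$.

**Lemma 3.** *Let $g\in G$ be supported in $[0,1]$, and let $w$ represent $U(jgj^{-1})$. Then*
$$\Lambda(w)=\lim_{\varepsilon\to0}W_\varepsilon wW_\varepsilon^*$$
*exists strongly and represents $U(g)$. For $\phi$ as above,*
$$\Lambda\big(\operatorname{Ad}U(j\phi j^{-1})(w)\big)=\operatorname{Ad}U(\phi)(\Lambda(w)).\tag{2}$$

*Proof.* For some $r<1$, $g$ is a product of an element supported in $[0,r]$ and one supported in $[1-r,1]$. The two cases are treated alike, so assume $g$ is supported in $[0,r]$.

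Then $w=\alpha_j(y)$, where $y\in\mathcal A(0,r)$ represents $U(g)$, and $W_\varepsilon wW_\varepsilon^*=\alpha_{j_\varepsilon}(y)$. We show that $\alpha_{j_\varepsilon}(y)\to y$. This also gives (2), because $\operatorname{Ad}U(j\phi j^{-1})\circ\alpha_j=\alpha_j\circ\operatorname{Ad}U(\phi)$.

Let $k(x)=2-1/x$ on $[0,1]$ and $k(x)=x$ for $x\ge1$. The map $\alpha_k$ is defined and normal on each $\mathcal A(0,R)$, and it is the identity on $\mathcal A(1,R)$. With $\sigma_\lambda=\operatorname{Ad}U(x\mapsto\lambda x)$ we have, for small $\varepsilon$,
$$\alpha_{j_\varepsilon}(y)=\sigma_\varepsilon\alpha_k\sigma_{1/\varepsilon}(y).$$

Just to the right of $0$, $g(x)=x/(1+sx)$ for some $s$. Hence $\sigma_{1/\varepsilon}(y)$ represents a map equal to $x/(1+\varepsilon sx)$ on $[0,1]$.

Choose $\gamma\in G$ supported in $[0,3]$ and equal to $x/(1+x)$ on $[0,2]$. Let $z$ represent $U(\gamma)$, and put
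$$z_\varepsilon=z^*\sigma_{1/(1+\varepsilon s)}(z)\in\mathcal A(0,4).$$
Then $z_\varepsilon\to1$ strongly, and $z_\varepsilon$ also represents a map equal to $x/(1+\varepsilon sx)$ on $[0,1]$. So $z_\varepsilon^*\sigma_{1/\varepsilon}(y)$ lies in some $\mathcal A(1,R)$ and is fixed by $\alpha_k$. This gives the exact identity
$$\alpha_{j_\varepsilon}(y)\,y^*=\sigma_\varepsilon\big(\alpha_k(z_\varepsilon)z_\varepsilon^*\big).$$

Since $\Omega$ is dilation invariant and $\alpha_k(z_\varepsilon)z_\varepsilon^*\to1$, we get $\alpha_{j_\varepsilon}(y)y^*\Omega\to\Omega$. These unitaries all lie in $\mathcal A(-\infty,r)$, for which $\Omega$ is separating. Hence they converge strongly to $1$. ∎

**Proposition 4.** *Let $X(x)=(x_1,x,x_3,x_4)$, for $x\in[b,c]$, be configurations. The generators $K_x=K_{X(x)}$ can be normalized so that $K_x\preceq K_y$ whenever $x\le y$.*

*Proof.* Changing $h$ conjugates $V$ by a unitary, so we may assume $h[x_1,x_3]=[0,1]$. Put $\phi_t^x=h\exp(ta_{X(x)})h^{-1}$. This map preserves $[0,1]$, has derivative $e^t$ at both endpoints, and is independent of $x$ outside $[0,1]$.

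The arcs $[x_1,c]$ and $[b,x_3]$ have length less than $\pi$. Choose $\gamma_1,\gamma_2\in G$ with $\gamma_1q=jh$ on the first arc and $\gamma_2q=jh$ on the second. The vectors $\xi_i=U(\gamma_i)\Omega$ are cyclic and separating for every local algebra.

Let $M_x=\mathcal A(-\infty,jh(x))$. Let $\Delta_x=e^{-2\pi H_x}$ be the relative modular operator defined by the closure of the form
$$u\xi_2\longmapsto\|u^*\xi_1\|^2,\qquad u\in M_x .$$
For $x\le y$ the form of $\Delta_y$ extends that of $\Delta_x$. Hence $\Delta_y\le\Delta_x$, that is, $H_x\preceq H_y$.

The group $\operatorname{Ad}\Delta_x^{it}$ is the modular group of $\xi_1$ on $M_x$, and the time-reversed modular group of $\xi_2$ on $M_x'$ [T, §IX.3]. By the Bisognano–Wichmann formula, it agrees with $\operatorname{Ad}U(j\phi^x_{-2\pi t}j^{-1})$ on both algebras. They generate $B(\mathcal H)$, so $e^{itH_x}$ represents $U(j\phi_t^xj^{-1})$.

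Fix $K_b$. Since $\phi_t^x\phi_{-t}^b$ is supported in $[0,1]$, Lemma 3 defines
$$u_x(t)=\Lambda(e^{itH_x}e^{-itH_b}),$$
which represents $U(\phi_t^x\phi_{-t}^b)$. The map $\Lambda$ is multiplicative, so (2) gives
$$u_x(t+s)=u_x(t)\,e^{itK_b}u_x(s)e^{-itK_b}.$$
Thus $u_x(t)e^{itK_b}$ is a one-parameter unitary group representing $U(\phi_t^x)$. It is weakly measurable, hence strongly continuous. Let $K_x$ be its generator. Then
$$e^{itK_y}e^{-itK_x}=\lim_{\varepsilon\to0}W_\varepsilon e^{itH_y}e^{-itH_x}W_\varepsilon^*,$$
and Lemma 2(b) finishes the proof. ∎

## 4. Energy bounds

Write $X\le X'$ if $[x_1,x_2]\subset[x_1',x_2']$ and $[x_3,x_4]\subset[x_3',x_4']$. A cyclic relabelling of the points replaces $a_X$ by $-a_X$, so Proposition 4 applies to each of the four points. Move them one at a time. All intermediate tuples are configurations, and we get
$$X\le X'\ \Longrightarrow\ K_X\preceq K_{X'}+\text{const}.\tag{3}$$

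Every $X$ satisfies $X_-\le X\le X_+$ with $X_\pm$ symmetric. Take as their first arcs the intersection and the union of $[x_1,x_2]$ and $[x_3-\pi,x_4-\pi]$. The inequalities defining a configuration show that both have length in $(0,\pi)$.

By Bargmann's theorem, $V|_{\mathrm{SL}_2(\mathbb R)}$ lifts to a unitary representation of the universal cover. Let $P(f)$, $f\in\mathfrak m$, be its self-adjoint generators, and put $L=P(1)$.

This representation has positive energy. Indeed,
$$d_{(0,3\pi/4)}-d_{(0,\pi/2)}=\sin^2\theta,$$
so (3) and Lemma 2(a), applied to smooth vectors, show that $P(\sin^2\theta)$ is bounded below. Dilations conjugate this operator to each of its positive multiples, so it is positive. By rotation $P(\cos^2\theta)\ge0$, and hence $L\ge0$.

Put
$$\mathcal D=\operatorname{dom}L,\qquad\|\psi\|_1=\|(1+L)\psi\|,\qquad\mathcal D^\infty=\bigcap_n\operatorname{dom}L^n.$$
As in any positive energy representation [W, §A.2], each $P(f)$ is bounded from $\mathcal D$ to $\mathcal H$. Moreover $V(m)$ preserves $\mathcal D$ and $\mathcal D^\infty$, and is bounded on $\mathcal D$ locally uniformly in $m\in\mathrm{SL}_2(\mathbb R)$.

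Since $e^{2\pi iL}$ is a scalar, $L$ is diagonalizable and its eigenvalues differ by integers. Fix a unit eigenvector $\psi_0$.

**Proposition 5.** *We have $\mathcal D\subset\operatorname{dom}K_X$. Normalize $K_X$ by $\langle\psi_0,K_X\psi_0\rangle=0$. On the set of generic configurations, $\|K_X\psi\|\le C\|\psi\|_1$ with $C$ locally uniform, and $X\mapsto K_X\psi$ is weakly continuous for each $\psi\in\mathcal D$.*

*Proof.* By (3), $B_-\preceq K_X\preceq B_+$, where $B_\pm=P(a_{X_\pm})+\text{const}$. Lemma 2(a), applied to $K_X$ and to $-K_X$, gives
$$\|K_X\psi\|^2\le\|B_+\psi\|^2+\|B_-\psi\|^2+2\|\psi\|^2\le C^2\|\psi\|_1^2 .$$

If only $x_4$ varies, in a small compact interval, Proposition 4 gives a monotone normalization of the whole family. The same $B_\pm$ then serve for all its members. If $X$ is generic, then $x_1,x_2,x_3$ are distinct modulo $\pi$. So every nearby configuration arises by varying $x_4$ and applying an element of $\mathrm{SL}_2(\mathbb R)$ near $1$. This gives a locally uniform bound, which survives subtracting the expectation in $\psi_0$.

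For a unit vector $\psi\in\mathcal D$, the spectral theorem now gives
$$\chi_X^\psi(t):=\langle\psi,e^{itK_X}\psi\rangle=1+it\langle\psi,K_X\psi\rangle+O(t^2),\tag{4}$$
locally uniformly in generic $X$. Let $X_n\to X$. By Lemma 1(b), for each fixed $t$,
$$\chi_{X_n}^\psi(t)\chi_X^{\psi_0}(t)-\chi_{X_n}^{\psi_0}(t)\chi_X^\psi(t)\longrightarrow0 .$$
By (4) the left side is $it\langle\psi,(K_{X_n}-K_X)\psi\rangle+O(t^2)$, uniformly in $n$. Let $n\to\infty$ and then $t\to0$. We get $\langle\psi,K_{X_n}\psi\rangle\to\langle\psi,K_X\psi\rangle$. Polarization and the uniform bound give weak continuity. ∎

Call a vector field *basic* if it lies in $\mathfrak m$ or equals $a_X$ with $X$ generic. For basic $f$, let $K(f)$ be the generator of $V(\exp tf)$ with zero expectation in $\psi_0$.

## 5. The stress-energy tensor

A *spline* is a real $C^1$ function on $\tilde S$ that is piecewise in $\mathfrak m$, with finitely many pieces. The operator $Df=f'''+4f'$ is skew-adjoint with kernel $\mathfrak m$. For a spline, $Df=\sum c_i\delta_{y_i}$, where $c_i$ is the jump of $f''$ at the knot $y_i$. This measure annihilates $\mathfrak m$. Hence a spline with at most three knots, distinct modulo $\pi$, lies in $\mathfrak m$.

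A *grid* is a finite $\pi$-periodic set $Y\subset\tilde S$ with at least eight points. Let $\mathcal S_Y$ be the space of splines with knots in $Y$. For consecutive points $p_1<p_2<p_3<p_4$ of $Y$, define the *B-spline*
$$b=a_{(p_1,p_3,p_4,p_2+\pi)}-a_{(p_1,p_2,p_4,p_2+\pi)}.\tag{5}$$
Both configurations are generic. The function $b$ is supported in $[p_1,p_4]$, and $b''$ has a nonzero jump at $p_1$.

Subtracting multiples of B-splines removes knots one at a time, until three consecutive grid points remain. This has two consequences.

- $\mathcal S_Y$ is spanned by $\mathfrak m$ and the B-splines of $Y$.
- A spline supported in a closed arc of length less than $\pi$ is a combination of B-splines supported in that arc.

**Proposition 6.** *There is a linear map $T$ from splines to operators on $\mathcal D$ such that $T(f)=K(f)|_{\mathcal D}$ for all basic $f$.*

*Proof.* Fix a grid $Y=\{y_1,\dots,y_n\}$. Let $\mathcal F_Y$ consist of $\mathfrak m$ and the $a_X$ with $X\subset Y$ generic. Choose a basis $f_1,\dots,f_d$ of $\mathcal S_Y$ from $\mathcal F_Y$. It suffices to prove that $K(f)=\sum\lambda_kK(f_k)$ on $\mathcal D$ whenever $f=\sum\lambda_kf_k\in\mathcal F_Y$.

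Let $G_Y$ be the set of PM maps of $\tilde S$ with knots in $Y$. Identify such a map with its tuple of pieces $(m_1,\dots,m_n)\in\mathrm{SL}_2(\mathbb R)^n$, where $m_i$ acts on $[y_i,y_{i+1}]$. With cyclic indices, the $C^1$ conditions read
$$m_{i-1}^{-1}m_i=\exp\big(r_i\sin^2(\theta-y_i)\big),\qquad r_i\in\mathbb R.$$
The only constraint on $(m_n,r_1,\dots,r_n)$ is that the product of these exponentials is $1$. The product map is a submersion at $r=0$, because the fields $\sin^2(\theta-y_i)$ span $\mathfrak m$. So near the identity $G_Y$ is a submanifold, with tangent space $\mathcal S_Y$.

For $g\in G_Y$ near the identity, put $f_k^g=a_{gX}$ if $f_k=a_X$, and $f_k^g=f_k$ if $f_k\in\mathfrak m$. Then $\exp(sf_k^g)\circ g$ lies in $G_Y$ and depends smoothly on $(s,g)$. Define
$$g_0=\mathrm{id},\qquad g_k=\exp(s_kf_k^{g_{k-1}})\circ g_{k-1}.$$
By the inverse function theorem, $s\mapsto g_d$ parametrizes a neighbourhood of the identity in $G_Y$. The curve $\exp(tf)$ lies in $G_Y$ and has coordinates $s_k(t)=\lambda_kt+O(t^2)$. Therefore
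$$e^{itK(f)}=\zeta(t)\,u_d(t)\cdots u_1(t),\qquad u_k(t)=\exp\big(is_k(t)K(f_k^{g_{k-1}})\big),\qquad|\zeta(t)|=1 .$$

Let $\psi\in\mathcal D$ be a unit vector. By Proposition 5, both $(u_k-1)\psi$ and $(u_k^*-1)\psi$ are $O(t)$. Apply the identity
$$\langle\psi,(uv-1)\psi\rangle=\langle\psi,(u-1)\psi\rangle+\langle\psi,(v-1)\psi\rangle+\langle(u^*-1)\psi,(v-1)\psi\rangle$$
repeatedly. With (4) and the continuity in Proposition 5, this gives
$$\langle\psi,u_d\cdots u_1\psi\rangle=1+it\sum_k\lambda_k\langle\psi,K(f_k)\psi\rangle+o(t).$$
Taking $\psi=\psi_0$ shows that $\zeta(t)=1+o(t)$. For general $\psi$ we conclude that $\langle\psi,K(f)\psi\rangle=\sum\lambda_k\langle\psi,K(f_k)\psi\rangle$. Polarization finishes the proof. ∎

We now extend $T$ to smooth functions. Let $\Pi$ be the $L^2$ projection onto $\mathfrak m$. Fix $z_1,z_2,z_3$ distinct modulo $\pi$, and $\ell_i\in\mathfrak m$ with $\ell_i(z_k)=\delta_{ik}$. For $y\in\tilde S$ there is a unique spline $\varphi_y$ with
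$$\Pi\varphi_y=0,\qquad D\varphi_y=\delta_y-\sum_i\ell_i(y)\delta_{z_i},$$
because the last measure annihilates $\mathfrak m$. Put $\Phi(y)=T(\varphi_y)$. A spline with $Df=\sum c_i\delta_{y_i}$ equals $\Pi f+\sum c_i\varphi_{y_i}$. Hence
$$T(f)=T(\Pi f)+\int_{\tilde S}\Phi(y)\,(Df)(dy).\tag{6}$$

Apply (6) to $a_X$, where $X=(y,x_2,x_3,x_4)$ has four points distinct modulo $\pi$ and only $y$ varies. This field has four zeros distinct modulo $\pi$, so it is not in $\mathfrak m$. Its jump at $y$ is therefore nonzero. The jumps and $\Pi a_X$ depend continuously on $y$.

Solving (6) for $\Phi(y)$ and using Proposition 5, we find that $y\mapsto\Phi(y)\psi$ is weakly continuous. By compactness, $\|\Phi(y)\psi\|\le C\|\psi\|_1$ uniformly in $y$. So (6), read as a weak integral, defines a symmetric operator $T(f)$ on $\mathcal D$ for every real smooth $f$. It has zero expectation in $\psi_0$, and
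$$\|T(f)\psi\|\le C\|f\|_{C^3}\|\psi\|_1 .\tag{7}$$

Say that $f_n\to f$ *boundedly* if the convergence is uniform and the $f_n''$ have uniformly bounded variation. This notion is invariant under smooth changes of coordinate. It implies that $Df_n\to Df$ weak-$*$ as measures, so $T(f_n)\psi\to T(f)\psi$ weakly.

Every smooth $f$ supported in an interval $I$ of length less than $\pi$ is a bounded limit of splines supported in $I$. To see this, use an affine coordinate $x$ on $I$, in which $\mathfrak m$ consists of the quadratic polynomial vector fields. Put
$$f_n(x)=\sum_kf(k/n)\,N(nx-k),\qquad N=1_{[0,1]}*1_{[0,1]}*1_{[0,1]}.$$
Then $f_n\to f$ uniformly. The measure $f_n'''$ consists of $O(n)$ point masses. Each is $n^2$ times a third difference of $f$, hence $O(1/n)$. By a partition of unity, every smooth function is a bounded limit of splines.

Let $\mathcal B^\infty(J)$ be the $*$-algebra of elements of $\mathcal B(J)$ that are norm-smooth under $\operatorname{Ad}e^{itL}$. It preserves $\mathcal D$ and $\mathcal D^\infty$. By smearing and inner continuity it is weakly dense in $\mathcal B(J)$. So if a closable operator on $\mathcal D^\infty$ commutes with $\mathcal B^\infty(J)$, its closure commutes with $\mathcal B(J)$.

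**Proposition 7.** *Let $f$ be real and smooth.*

(a) *For $m\in\mathrm{SL}_2(\mathbb R)$, the operator $V(m)T(f)V(m)^*-T(m_*f)$ is a scalar. It is zero if $m$ is a rotation.*

(b) *$T(f)$ preserves $\mathcal D^\infty$, satisfies $[L,T(f)]=iT(f')$ there, and is essentially self-adjoint on every core of $L$.*

(c) *If $\operatorname{supp}f\subset I$, then $\overline{T(f)}$ is affiliated with $\mathcal B(I)$.*

*Proof.* (a) For basic $f$, the self-adjoint operators $V(m)K(f)V(m)^*$ and $K(m_*f)$ generate the same projective one-parameter group. The assertion extends by linearity and bounded limits. For rotations, the expectation in $\psi_0$ shows that the scalar is zero.

(b) Put $f_t=f(\cdot-t)$. For $\psi\in\mathcal D^\infty$, the vector $e^{itL}T(f)\psi=T(f_t)e^{itL}\psi$ is smooth in $t$, by (7). This gives invariance and the commutator. The operator bound (7) for the symmetric operator $T(f')$ implies a form bound by a multiple of $1+L$ [RS, Theorem X.18]. Nelson's commutator theorem [RS, Theorem X.37] now applies.

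(c) Let $b=a_{X'}-a_X$ be a B-spline (5) supported in $I$. The two flows agree outside its support, so $e^{itK_{X'}}e^{-itK_X}\in\mathcal B(I)$. Differentiating at $t=0$ on $\mathcal D$ shows that $T(b)$ commutes with $\mathcal B^\infty(I')$. By linearity, bounded limits and a partition of unity, so does $T(f)$. Haag duality gives (c). ∎

## 6. The Virasoro relations

Extend $T$ complex-linearly. On $\mathcal D^\infty$ put
$$\Theta(f,g)=[T(f),T(g)]-iT(fg'-f'g).$$

**Proposition 8.** *$\Theta(f,g)$ is a scalar for all smooth $f,g$.*

*Proof.* Proposition 7 gives three facts.

1. $\Theta(f,g)$ is a scalar if $f$ or $g$ lies in $\mathfrak m_{\mathbb C}$. This is the derivative of part (a).
2. $\Theta(f,g)=0$ if $f$ and $g$ have disjoint supports. This follows from part (c) and a partition of unity.
3. $e^{itL}\Theta(f,g)e^{-itL}=\Theta(f_t,g_t)$.

Let $e_n(\theta)=e^{in\theta}$. By Proposition 7(b), $T(e_n)$ lowers the eigenvalue of $L$ by $n$. Take eigenvectors $\psi,\xi$ of $L$ with eigenvalues $\lambda$ and $\lambda-r$, where $|r|>4$. Put
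$$p(n)=\langle\xi,\Theta(e_n,e_{r-n})\psi\rangle .$$
Moving one factor onto $\xi$ and using (7) gives $p(n)=O(|n|^6)$. In the same way, the matrix elements of $\Theta(f,g)$ are continuous in $f,g\in C^4$. Hence
$$\langle\xi,\Theta(f,g)\psi\rangle=\sum_np(n)\hat f(n)\hat g(r-n).$$
By fact 2, the Fourier multiplier $p$ does not increase supports. Its convolution kernel is therefore a distribution supported at $0$. So $p$ is a polynomial, of degree at most 6.

Since $\xi\perp\psi$, fact 1 shows that $p$ vanishes at $0,\pm2,r,r\pm2$. Antisymmetry gives $p(r-n)=-p(n)$, so $p$ also vanishes at $r/2$. These seven points are distinct because $|r|>4$. Hence $p=0$.

By fact 3, the matrix elements of $\Theta(f_t,g_t)$ between vectors of $\mathcal D^\infty$ are thus trigonometric polynomials in $t$, of degree at most 4.

By bilinearity we may assume that $f$ and $g$ are each supported in an arc shorter than $\pi/4$. Let $J$ be any interval shorter than $\pi/4$, and let $y\in\mathcal B^\infty(J)$. For $t$ in a nonempty open set, the supports of $f_t$ and $g_t$ lie in $J'$, so $[\Theta(f_t,g_t),y]=0$. The matrix elements of this commutator are trigonometric polynomials, so it vanishes for all $t$.

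The operator $\Theta(f,g)$ has an adjoint defined on $\mathcal D^\infty$, so it is closable. Its closure commutes with $\mathcal B(J)$ for every short $J$, hence with $B(\mathcal H)$. It is therefore a scalar. ∎

On the span of the eigenvectors of $L$ we now have
$$[T(e_m),T(e_n)]=(m-n)T(e_{m+n})+\omega_m\delta_{m+n,0}$$
with real $\omega_m$. As usual, the Jacobi identity gives $\omega_m=\frac c{12}(m^3-m)+2\beta m$ for some real $c,\beta$. So
$$L_n=T(e_n)+\beta\delta_{n,0}$$
is a unitary representation of the Virasoro algebra with central charge $c$. The operator $L_0$ equals $L$ plus a constant. It is positive, since $2L_0=L_1L_{-1}$ on the lowest eigenspace. Also $e^{2\pi iL_0}$ is a scalar.

Such a representation integrates to a strongly continuous projective representation $V'$ of $\mathrm{Diff}^+(\tilde S)$, in which $e^{i\overline{T(f)}}$ represents $V'(\exp f)$. This is the theorem of Goodman–Wallach and Toledano Laredo [GW, TL]; see [CKLW, §3.2]. By construction, $V'=V$ on $\mathrm{SL}_2(\mathbb R)$.

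The group of diffeomorphisms compactly supported in an interval is simple [Th], so it is generated by exponentials of vector fields supported there. By Proposition 7(c) and outer continuity, $V'$ is therefore local for $\mathcal B$. The proof of (1) then gives $\operatorname{Ad}V'(g)\mathcal B(I)=\mathcal B(gI)$ whenever $I$ and $gI$ are shorter than $\pi$.

## 7. Proof of Theorem A

### Piecewise Möbius covariance implies conformal covariance

Let $I\subset S$ be an interval with a lift $\tilde I\subset\tilde S$. The PM map $h\circ(q|_{\tilde I})^{-1}$ induces an isomorphism $\iota_{\tilde I}:\mathcal A(I)\to\mathcal B(\tilde I)$. These isomorphisms respect restriction. If $m\in\mathrm{SL}_2(\mathbb R)$ covers the Möbius map $\bar m$, then
$$\operatorname{Ad}V(m)\circ\iota_{\tilde I}=\iota_{m\tilde I}\circ\operatorname{Ad}U(\bar m).\tag{8}$$

For $\phi\in\mathrm{Diff}^+(S)$ with a lift $\tilde\phi$, define
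$$\beta_{\phi,I}=\iota_{\tilde\phi\tilde I}^{-1}\circ\operatorname{Ad}V'(\tilde\phi)\circ\iota_{\tilde I}:\ \mathcal A(I)\to\mathcal A(\phi I).$$
By (8) with $m=-1$, this is independent of both lifts. The maps $\beta_{\phi,I}$ respect composition and restriction, and depend only on $\phi|_I$. For Möbius $\phi$ they equal $\operatorname{Ad}U(\phi)$.

Say that a unitary $W$ *implements* $\phi$ if $\operatorname{Ad}W=\beta_{\phi,I}$ on $\mathcal A(I)$ for all $I$. Such a $W$ is unique up to a phase. By additivity it suffices to check the condition on short intervals.

Suppose $\phi$ is supported in $J_0\Subset J$. Let $\hat\phi$ be the copy of $\phi$ on one lift $\tilde J$, extended by the identity. Put
$$W=\iota_{\tilde J}^{-1}(V'(\hat\phi))\in\mathcal A(J_0).$$
Then $\operatorname{Ad}W=\beta_{\phi,I}$ for $I\subset J$, and both maps are trivial for $I$ disjoint from $J_0$. Every sufficiently short interval is of one of these two kinds, so $W$ implements $\phi$. Its projective class depends continuously on $\phi$.

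Near the identity, every diffeomorphism factors continuously as a product of two diffeomorphisms supported in two fixed intervals. Since $\mathrm{Diff}^+(S)$ is connected, all diffeomorphisms are implemented, and the implementers form a strongly continuous projective representation. This representation extends $U$ and is covariant. It is local by Haag duality. Thus $\mathcal A$ is conformal.

### The converse

Let $\mathcal A$ be conformal. The group $G$ is generated by the Möbius maps and the flows on $S$ glued from four alternating dilations [W, Theorem B.1.4]. Each such flow is implemented by unitaries that act covariantly on the net, and act as the prescribed dilation on each of the four intervals [W, Proposition 5.1.6, Corollary 5.1.7].

Let $W$ be a word in these unitaries and the Möbius unitaries, and let $g\in G$ be the corresponding map. It suffices to prove that $\operatorname{Ad}W$ is trivial on $\mathcal A(J)$ whenever $g|_J=\mathrm{id}$. This gives locality, and the case $g=\mathrm{id}$ gives the group relations.

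The automorphism $\beta=\operatorname{Ad}W|_{\mathcal A(J)}$ preserves the algebra of each subinterval. It is trivial on subintervals that avoid a certain finite set. By additivity we may assume that this set meets $J$ in a single point $p$.

For an interval $I$ with $p\notin I$, put $\rho_I=\mathrm{id}$. For $p\in I$, put
$$\rho_I=\operatorname{Ad}U(\phi)^*\circ\beta\circ\operatorname{Ad}U(\phi),$$
where the diffeomorphism $\phi$ is the identity near $p$ and maps $I$ into $J$. These maps agree on short intervals. By additivity they define a locally normal representation $\rho$ of $\mathcal A$ on $\mathcal H$.

Every locally normal representation of a conformal net is covariant under a strongly continuous unitary representation of the universal cover of the Möbius group [DFK]. Call it $U_\rho$.

Let $I$ have $p$ as an endpoint. For the dilations of $I$, the representations $U_\rho$ and $U$ have the same adjoint action on $\mathcal A(I)$ and on $\mathcal A(I')$, so they differ by phases. Thus $\Omega$ is an eigenvector for these dilations under $U_\rho$. By Mautner's lemma it is invariant under $U_\rho$.

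Now take an interval $I$ with $p\notin\bar I$. For $y\in\mathcal A(I)$ and $m$ near $1$ we get $U_\rho(m)y\Omega=U(m)y\Omega$. Hence $U_\rho=U$. Covariance then gives $\rho_I=\mathrm{id}$ for every $I$, so $\beta=\mathrm{id}$. ∎

## References

- [BDL] D. Buchholz, S. Doplicher, R. Longo, On Noether's theorem in quantum field theory, *Ann. Phys.* 170 (1986).
- [CKLW] S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, From vertex operator algebras to conformal nets and back, *Mem. Amer. Math. Soc.* 254 (2018).
- [CW] S. Carpi, M. Weiner, On the uniqueness of diffeomorphism symmetry in conformal field theory, *Commun. Math. Phys.* 258 (2005).
- [DFK] C. D'Antoni, K. Fredenhagen, S. Köster, Implementation of conformal covariance by diffeomorphism symmetry, *Lett. Math. Phys.* 67 (2004).
- [DIT] S. Del Vecchio, S. Iovieno, Y. Tanimoto, Solitons and nonsmooth diffeomorphisms in conformal nets, arXiv:1811.04501.
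- [GLW] D. Guido, R. Longo, H.-W. Wiesbrock, Extensions of conformal nets and superselection structures, *Commun. Math. Phys.* 192 (1998).
- [GW] R. Goodman, N. Wallach, Projective unitary positive-energy representations of Diff(S¹), *J. Funct. Anal.* 63 (1985).
- [HT1] A. Henriques, J. Tener, Every conformal net has an associated unitary VOA, arXiv:2507.20735.
- [HT2] A. Henriques, J. Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.
- [KLLMS] I. H. Kim, X. Li, T.-C. Lin, J. McGreevy, B. Shi, Chiral Virasoro algebra from a single wavefunction, arXiv:2403.18410.
- [KLM] Y. Kawahigashi, R. Longo, M. Müger, Multi-interval subfactors and modularity of representations in conformal field theory, *Commun. Math. Phys.* 219 (2001).
- [Kö] S. Köster, Absence of stress energy tensor in CFT₂ models, arXiv:math-ph/0303053.
- [LX] R. Longo, F. Xu, Topological sectors and a dichotomy in conformal field theory, *Commun. Math. Phys.* 251 (2004).
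- [MTW] V. Morinelli, Y. Tanimoto, M. Weiner, Conformal covariance and the split property, *Commun. Math. Phys.* 357 (2018).
- [RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics II*, Academic Press, 1975.
- [SW] B. Schroer, H.-W. Wiesbrock, Modular theory and geometry, *Rev. Math. Phys.* 12 (2000).
- [SZ] Ş. Strătilă, L. Zsidó, *Lectures on von Neumann Algebras*, Abacus Press, 1979.
- [T] M. Takesaki, *Theory of Operator Algebras II*, Springer, 2003.
- [Th] W. Thurston, Foliations and groups of diffeomorphisms, *Bull. Amer. Math. Soc.* 80 (1974).
- [TL] V. Toledano Laredo, Integrating unitary representations of infinite-dimensional Lie groups, *J. Funct. Anal.* 161 (1999).
- [W] M. Weiner, *Conformal covariance and related properties of chiral QFT*, PhD thesis, Università di Roma "Tor Vergata", 2005, arXiv:math/0703336.
- [W06] M. Weiner, Conformal covariance and positivity of energy in charged sectors, *Commun. Math. Phys.* 265 (2006).
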